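# Dynamics of Automorphisms of Blowups of Projective Space: Positive entropy and primitivity

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

We study automorphisms of the manifolds obtained from complex projective space by a sequence
$$X=X_m\to X_{m-1}\to\cdots\to X_0={\bf P}^n \tag{0.1}$$
of blowups along smooth, connected centers of codimension at least 2. We call $X$ a *smooth blowup* of ${\bf P}^n$, and we use the same term with any projective manifold in place of ${\bf P}^n$. The $p$th dynamical degree $\delta_p(f)$ of an automorphism $f$ is the spectral radius of $f^*$ on $H^{p,p}(X)$. By the theorems of Gromov and Yomdin, the entropy of $f$ is $\max_p\log\delta_p(f)$.

For $n=2$ there are many automorphisms of positive entropy (see [M], [U]). For $n=3$, Bedford and Kim [BK] constructed *pseudo*-automorphisms of positive entropy on blowups of ${\bf P}^3$, with $\delta_1=\delta_2\approx1.28064$. Apart from one parameter value, they showed that these maps are not birationally conjugate to automorphisms. Further pseudo-automorphisms are given in [PZ], [Bl] and [BCK]. Bedford asked whether a smooth blowup of ${\bf P}^3$ can carry a true automorphism of positive entropy (see [T, Question 1] and [Le, Question 1]). The earlier results on this question that we know of are all obstructions: [T], [BC], [Le], [LL]. The answer is yes, in every dimension:

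**Theorem 1.** *Let $g$ be an automorphism of positive entropy of a smooth rational surface $S$, and let $n\ge3$. Then there is a smooth blowup $X$ of ${\bf P}^n$ with an automorphism $f$ which is birationally conjugate to $g\times id$ on $S\times({\bf P}^1)^{n-2}$. In particular, $f$ has the same entropy as $g$.*

In dimension 3 this produces every possible entropy. Let $W_N$ denote the Weyl group acting on the Picard lattice ${\bf Z}^{1,N}$ of the plane blown up at $N$ points.

**Theorem 2.** *Every automorphism $f$ of positive entropy of a smooth blowup of ${\bf P}^3$ is rationally semiconjugate to an automorphism $g$ of a smooth rational surface, and $\delta_1(f)=\delta_2(f)=\delta_1(g)$. The positive entropies which occur on smooth blowups of ${\bf P}^3$ are exactly the numbers $\log\lambda$, where $\lambda>1$ is the spectral radius of an element of some $W_N$. The smallest is given by Lehmer's number $\lambda\approx1.17628$.*

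An automorphism $f$ of $X$ is *primitive* if it is not semiconjugate, by a dominant rational map $X\dashrightarrow B$ with $0<\dim B<\dim X$, to a birational map of $B$. We say that $f$ is *strongly primitive* if all $f^k$, $k\ge1$, are primitive. Oguiso and Truong [OT] found a primitive automorphism of positive entropy on a rational threefold. Lesieutre [Le] proved that there is none on a smooth blowup of ${\bf P}^3$, and his analysis fibers an iterate over a surface. The exact list of entropies in Theorem 2 requires this for $f$ itself.

Lesieutre's theorem fails in dimension 4:

**Theorem 3.** *There is a smooth blowup $X$ of ${\bf P}^4$, whose centers are a $K3$ surface and ten rational surfaces, with the following property. There is a subgroup $G$ of finite index in $W_{10}$ such that each $w\in G$ is induced by an automorphism $f$ of $X$. If $w$ has spectral radius $\lambda>1$, then $f$ is strongly primitive,*
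$$\delta_1(f)=\delta_3(f)=\lambda,\qquad\delta_2(f)=\lambda^2,$$
*and the entropy of $f$ is $2\log\lambda$.*

Such $w$ exist, since a power of the Coxeter element lies in $G$. The manifold $X$ is a blowup of a nodal cubic fourfold along ten mutually incident planes. Cubics with ten such planes were studied by Dolgachev and Markushevich [DM]. Secci [Se] has studied the blowup of a cubic fourfold along at most eight planes. There he obtains the change of blowdown which corresponds to the quadratic Cremona map, and Proposition 4.3 below is its counterpart for our cubics. A related transformation, based on the Veronese surface, is in [FL]. The realization of a subgroup of finite index in $W_{10}$ is modeled on Coble's theory of ten-nodal sextics (see [DO]).

On the other hand, Lesieutre's theorem extends, up to an iterate, to all odd dimensions:

**Theorem 4.** *If a smooth blowup of ${\bf P}^n$ has a strongly primitive automorphism $f$ of positive entropy, then $n$ is even, and $\delta_p(f)=\delta_1(f)^{\min(p,n-p)}$ for all $p$.*

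We have not been able to decide whether such automorphisms exist for even $n\ge6$.

Finally, we determine how large the centers must be. Bayraktar and Cantat [BC] showed that centers of dimension at most $r$ give zero entropy if $n>2r+2$. Lesieutre and Litt [LL] reached $n>r+2$ under the hypothesis that the exceptional divisors have polyhedral nef cones. They asked whether centers of codimension at least 3 can ever turn a finite automorphism group into an infinite one. For manifolds they cannot:

**Theorem 5.** *If $X$ is a smooth blowup of a projective manifold $M$, and all centers have codimension at least 3, then a subgroup of finite index in ${\rm Aut}(X)$ descends to $M$. For $n\ge3$, an automorphism of positive entropy exists on some smooth blowup of ${\bf P}^n$ with centers of dimension at most $r$ if and only if $r\ge n-2$.*

In §1 we collect general facts and prove the first part of Theorem 5. Theorem 1 is proved in §2, and Theorem 2 in §3. In §4 we introduce the cubic fourfolds, and in §5 we prove Theorem 3. Theorem 4 is proved in §6. Two computations are left to the Appendices.

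## §1. Blowups and invariant fibrations.

Let $X$ be a projective manifold of dimension $n$. We write $N^1(X)$ for the space of real numerical divisor classes, and $\rho$ for its dimension. If $A$ is ample, the form $(u,v)\mapsto u\cdot v\cdot A^{n-2}$ has signature $(1,\rho-1)$ by the Hodge index theorem. For an automorphism $f$ we have
$$\delta_p(f)=\lim_{j\to\infty}\big((f^{j*}A)^p\cdot A^{n-p}\big)^{1/j}.$$
These numbers are birational invariants, $\delta_p(f^{-1})=\delta_{n-p}(f)$, and $\log\delta_p$ is concave in $p$. Thus the entropy is positive exactly when $\delta_1>1$.

Let $b:X\to Y$ be the blowup of a smooth center $Z$ of codimension $c$. Let $E$ be the exceptional divisor, and let $\ell$ be the class of a line in a fiber. Then $E\cdot\ell=-1$, $K_X\cdot\ell=1-c$, and $\ell^\perp=b^*N^1(Y)$. The class $\ell$ is primitive and effective, so the hyperplane $\ell^\perp$ determines it. The curves contracted by $b$ are those whose class is a multiple of $\ell$. Hence an automorphism which fixes $\ell$ preserves $E$ and descends to $Y$.

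Any divisor class can be written $D=b^*D'-(D\cdot\ell)E$, and $E\cdot(b^*D')^{n-1}=0$ because $\dim Z<n-1$. Expanding, we get
$$E\cdot D^{n-1}=(\ell\cdot D)\,R(D),\tag{1.1}$$
where $R$ is a polynomial of degree $n-2$ which takes integer values on integral classes.

**Lemma 1.1.** *At most $\rho(n-2)$ classes $\ell$ arise from blowdowns of $X$ with $c\ge3$.*

*Proof.* Let ${\rm Hess}(D)$ be the determinant of the bilinear form $(u,v)\mapsto u\cdot v\cdot D^{n-2}$ on $N^1(X)$. It is a polynomial of degree $\rho(n-2)$ in $D$, and it is nonzero when $D$ is ample. If $D\in\ell^\perp$, then $D|_E$ is pulled back from $Z$. When $\dim Z<n-2$, this gives $E\cdot D^{n-2}=0$, so $E$ lies in the kernel of the form. Thus ${\rm Hess}$ vanishes on the hyperplane $\ell^\perp$, and there are at most $\rho(n-2)$ such hyperplanes. ∎

*Proof of Theorem 5.* The group ${\rm Aut}(X)$ permutes the finite set in Lemma 1.1. So a subgroup of finite index descends through the last blowup, and the first statement follows by induction. Automorphisms of ${\bf P}^n$ have zero entropy, so positive entropy requires $r\ge n-2$. The converse is Theorem 1. ∎

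**Lemma 1.2.** *Let $f$ be an automorphism of positive entropy of a smooth blowup $X$ of ${\bf P}^n$. There are a stage $\mu:X\to X'$ of (0.1) and $k\ge1$ such that $f^k$ preserves each $\mu$-exceptional divisor and descends to an automorphism $f'$ of $X'$. Further, the last blowup in the construction of $X'$ has a center of codimension 2, and its exceptional divisor $E$ has infinite orbit under $f'$.*

*Proof.* As long as the class $\ell$ of the last blowup has finite orbit, we pass to an iterate and descend. We cannot reach ${\bf P}^n$, so we stop at a stage where $\ell$ has infinite orbit. By Lemma 1.1, $c=2$. If an iterate preserved $E$, it would permute the finitely many linear factors of the nonzero polynomial (1.1), and $\ell$ would have finite orbit. ∎

**Lemma 1.3.** *Suppose that $f\in{\rm Aut}(X)$ is semiconjugate to a birational map $g$ of $B$ by a dominant map $\pi:X\dashrightarrow B$. After changing the birational model of $B$, we may assume that $B$ is a projective manifold and $g$ is an automorphism. There is also a birational morphism from a projective manifold $\tilde X\to X$ such that $f$ lifts to an automorphism of $\tilde X$, and $\pi$ lifts to a morphism.*

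*Proof.* Sending a general point of $B$ to the closure of its fiber gives a generically injective rational map from $B$ to the Hilbert scheme of $X$. The map $f$ acts biregularly on the closure of the image, and it induces $g$ there. Now apply functorial resolution of singularities, first to this closure and then to the graph of $\pi$. ∎

Suppose now that $X$ is rational, so that ${\rm Pic}(X)\cong{\bf Z}^\rho$. Let $E$ be a prime divisor whose images $E_j=f^j(E)$ are distinct. Among any $\rho+1$ of them there is a linear equivalence
$$D:=\sum_{j\in I}a_jE_j\ \sim\ \sum_{j\in J}a_jE_j,\qquad a_j>0,\tag{1.2}$$
with $I$ and $J$ disjoint and nonempty.

For any effective divisor $E$, let ${\cal K}(E)\subset{\bf C}(X)$ be the field generated by the rational functions whose poles lie in finitely many of the $f^j(E)$. It is finitely generated and $f$-invariant, so it defines a semiconjugacy as in Lemma 1.3. If it has transcendence degree $n$, then some finite sum of the $f^j(E)$ is big.

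## §2. Automorphisms with positive entropy.

**Lemma 2.1.** *Let $y_1,\dots,y_n\in{\bf P}^n$ be linearly independent, and let $t_1,\dots,t_n\in{\bf P}^1$ be distinct. The blowup $V$ of ${\bf P}^n\times{\bf P}^1$ at the $n$ points $(y_i,t_i)$ is a smooth blowup of ${\bf P}^{n+1}$.*

*Proof.* Choose coordinates $[z_0:\cdots:z_n]$ in which $y_i$ is the point where only $z_i$ is nonzero. Let $t$ be a local coordinate at $t_i$, and consider the elementary transformation
$$([z],t)\mapsto([w],t)=([z_0:\cdots:tz_i:\cdots:z_n],t).$$
Its base ideal is the maximal ideal of $(y_i,t_i)$, and the base ideal of its inverse is $(t,w_i)$. So its graph is both the blowup of the point $(y_i,t_i)$ and the blowup of a hyperplane in one fiber.

Making these $n$ transformations, we see that $V$ is the blowup of $n$ disjoint hyperplanes of fibers in the bundle of one-dimensional quotients
$${\bf P}\big({\cal O}\oplus{\cal O}(-t_1)\oplus\cdots\oplus{\cal O}(-t_n)\big)\cong{\bf P}\big({\cal O}(1)\oplus{\cal O}^n\big)$$
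over ${\bf P}^1$. This bundle is the blowup of ${\bf P}^{n+1}$ along a linear subspace of codimension 2. ∎

*Proof of Theorem 1.* By a theorem of Nagata [Na], $S$ is a smooth blowup of ${\bf P}^2$. The periodic points of $g$ are Zariski dense [X]. We proceed by induction, starting from $(S,g)$.

Suppose that $X$ is a smooth blowup of ${\bf P}^n$, and that $f\in{\rm Aut}(X)$ has Zariski dense periodic points. Choose periodic points $y_1,\dots,y_n$ outside the exceptional locus whose images in ${\bf P}^n$ are linearly independent. Let $X^+$ be the blowup of $X\times{\bf P}^1$ at the finite set
$$\bigcup_{i=1}^n{\rm Orbit}(y_i)\times\{t_i\}.$$
Then $f\times id$ lifts to an automorphism of $X^+$, and its periodic points are again Zariski dense.

The map $X\times{\bf P}^1\to{\bf P}^n\times{\bf P}^1$ is a smooth blowup whose centers avoid the points $(y_i,t_i)$. So the blowup of $X\times{\bf P}^1$ at these $n$ points is a smooth blowup of $V$. We obtain $X^+$ from it by blowing up the remaining points. By Lemma 2.1, $X^+$ is a smooth blowup of ${\bf P}^{n+1}$. The statement about entropy follows from the birational invariance of the dynamical degrees. ∎

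## §3. Blowups of 3-space.

In this section $X$ is a smooth blowup of ${\bf P}^3$, and $f\in{\rm Aut}(X)$ has positive entropy. The conclusion of Theorem 2 is unchanged if we invert $f$, so we may assume that $\delta:=\delta_1(f)\ge\delta_2(f)$.

There is a nef class $\theta\ne0$ with $f^*\theta=\delta\theta$. As observed by Truong [T], $\theta^2=0$, because $\delta^2>\delta_2(f)$. Since $\delta>1$ is an algebraic unit, $\delta^j$ is irrational for $j\ne0$. The idea of playing this irrationality against the restriction of $\theta$ to a ruled surface is due to Lesieutre [Le].

Take $\mu$, $k$, $f'$ and $E$ from Lemma 1.2, and set $E_j=f'^j(E)$. Since $f^k$ fixes the $\mu$-exceptional divisors, we have $\theta=\mu^*\theta'$, where $\theta'$ is nef, $\theta'^2=0$ and $f'^*\theta'=\delta^k\theta'$.

**Lemma 3.1.** *We have $\theta'|_E=\kappa\alpha$, where $\kappa>0$ and $\alpha\ne0$ is an integral nef class on $E$ with $\alpha^2=0$.*

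*Proof.* Suppose that $\theta'|_E=0$. Then $\theta'\cdot E_j=0$ for all $j$. If $D$ is as in (1.2) and $A$ is ample, then $D^2\cdot A\ge0$ and $\theta'\cdot D\cdot A=\theta'^2\cdot A=0$. By the Hodge index theorem, $\theta'$ is proportional to the integral class $D$. This is impossible, because $\delta^k$ is irrational.

So $\theta'|_E$ is a nonzero isotropic class on the ruled surface $E$, which has Picard number 2. One of the two isotropic lines is spanned by the fiber $\ell$, so both are rational. ∎

We also write $\alpha$ for the corresponding curve class on $X'$, so that $\theta'\cdot E=\kappa\alpha$. Set $\gamma=\mu^*\alpha$, $\hat E=\mu^*E$ and $\hat E_j=f^{j*}\hat E$.

**Lemma 3.2.** *For all $j\in{\bf Z}$ we have $\gamma\cdot\hat E_j=0$. In particular, $\alpha\cdot E_j=0$.*

*Proof.* We have $\theta\cdot\hat E=\kappa\gamma$. Applying $f^{-j*}$ to a triple product gives
$$\kappa\,\gamma\cdot\hat E_j=\theta\cdot\hat E\cdot\hat E_j=\delta^{-j}\,\theta\cdot\hat E_{-j}\cdot\hat E=\delta^{-j}\kappa\,\gamma\cdot\hat E_{-j}.$$
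The numbers $\gamma\cdot\hat E_{\pm j}$ are integers, so they vanish for $j\ne0$. By the Cayley–Hamilton theorem, $\hat E$ is a linear combination of the $\hat E_j$ with $j>0$. This gives the case $j=0$. ∎

**Lemma 3.3.** *After replacing $k$ by a multiple, the divisor $D$ in (1.2) is nef, $\theta'\cdot D$ is a positive multiple of $\alpha$, and $f'^*D\ne D$ in $N^1(X')$.*

*Proof.* Let $C$ be a curve in $E\cap E_j$, $j\ne0$. On $E$ the class $\alpha$ is nef and orthogonal to the effective divisor $E_j|_E$. So $\alpha\cdot C=0$, and $C$ is a positive multiple of $\alpha$.

Since $E\cdot\ell\ne0$, the Cayley–Hamilton theorem gives $m>0$ with $E_m\cdot\ell\neq0$. So there is a curve $C\subset E\cap E_m$. Both $C$ and $f'^{-m}(C)\subset E\cap E_{-m}$ are positive multiples of $\alpha$. A positive rational eigenvalue of $f'^m_*$ must be 1, so $f'^m_*\alpha=\alpha$.

Replace $k$ by $km$, so that $f'$ fixes $\alpha$, and choose $D$ for this new $f'$. Now each $\theta'\cdot E_j$ is a positive multiple of $\alpha$, and hence so is $\theta'\cdot D$. A curve on which $D$ is negative must lie in $E_i\cap E_j$ for some $i\in I$, $j\in J$. Its class is then a multiple of $\alpha$, whereas $D\cdot\alpha=0$. So $D$ is nef. Finally, if $f'^*D=D$, then $f'^*$ would multiply $\theta'\cdot D$, and thus $\alpha$, by $\delta^k\ne1$. ∎

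*Proof of Theorem 2.* Consider the $f$-invariant field ${\cal K}={\cal K}(\hat E)$. By Lemma 3.3, $\gamma$ is a positive multiple of the nonzero product $\theta\cdot\mu^*D$ of two nef classes. It is therefore positive on every big class. By Lemma 3.2, no sum of the $\hat E_j$ is big, so ${\cal K}$ has transcendence degree at most 2.

The field ${\cal K}$ contains a nonconstant function $\varphi$ whose polar divisor on $X'$ is $D$. Suppose that the transcendence degree is 1. By Lüroth's theorem ${\cal K}={\bf C}(t)$, and $f'$ acts on $t$ by a Möbius transformation. So the class of the polar divisor of $t$ is invariant. But $\varphi$ is a rational function of $t$, so $D$ is a multiple of that class. This contradicts Lemma 3.3.

Thus ${\cal K}$ is the function field of a unirational, hence rational, surface. By Lemma 1.3, $f$ is semiconjugate to an automorphism $g$ of a smooth model. The product formula of Dinh and Nguyên [DN] states that $\delta_p(f)=\max_i\delta_i(g)\delta_{p-i}(f|\pi)$, where $\delta_q(f|\pi)$ are the relative dynamical degrees. Here the fibers are curves and $f$ is invertible, so the relative degrees equal 1. Hence $\delta_1(f)=\delta_2(f)=\delta_1(g)$.

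Together with Theorem 1, this shows that smooth blowups of ${\bf P}^3$ and rational surfaces have the same positive entropies. By Uehara [U], these are the logarithms of the spectral radii $\lambda>1$ of elements of the groups $W_N$. By McMullen [M], the least such $\lambda$ is Lehmer's number. ∎

## §4. Cubic fourfolds with ten planes.

Let $Y\subset{\bf P}^5$ be a cubic whose only singularity is an ordinary node $o$. We may write $Y=\{z_0q+c=0\}$, where $q$ is a nondegenerate quadratic form and $c$ is a cubic form in $z_1,\dots,z_5$. Then $\Sigma=\{q=c=0\}\subset{\bf P}^4$ is a smooth $K3$ surface of degree 6. Conversely, every smooth sextic of this form defines such a cubic. Projection from $o$ identifies the blowup $\hat Y$ of $Y$ at $o$ with the blowup of ${\bf P}^4$ along $\Sigma$ (see [Ha]).

A plane of $Y$ through $o$ projects to a line of $\Sigma$. A plane $P\subset Y$ which misses $o$ projects to a plane $\bar P$ on which $q$ divides $c$, so $C=\bar P\cap\Sigma$ is a conic. In this way the planes of $Y$ missing $o$ correspond bijectively to the conics of $\Sigma$. In Appendix B we check that
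$$P\cdot P'=1-C\cdot C'.\tag{4.1}$$

Let $h$ be the hyperplane class of $\Sigma$. A *configuration* is such a cubic $Y$, together with planes $P_1,\dots,P_{10}\subset Y\setminus\{o\}$, for which $h,C_1,\dots,C_{10}$ is a basis of ${\rm Pic}(\Sigma)$ and
$$h^2=6,\qquad h\cdot C_i=2,\qquad C_i^2=-2,\qquad C_i\cdot C_j=0\quad(i\ne j).\tag{4.2}$$
We write $L$ for the abstract lattice (4.2).

**Lemma 4.1.** *Configurations exist. In a configuration, the $P_i$ are the only planes in $Y$, and any two of them meet in exactly one point.*

*Proof.* In Appendix A we show that configurations exist, that $\Sigma$ contains no lines, and that its only conics are the $C_i$. These are smooth and thus disjoint. By (4.1), $P_i$ and $P_j$ meet. If they met in a line, its projection would meet $\{q=0\}$ in a point of $C_i\cap C_j$. ∎

**Lemma 4.2.** *In a configuration, any three of the planes span ${\bf P}^5$.*

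*Proof.* Suppose that $P_3$ lies in the hyperplane spanned by $P_1$ and $P_2$. Choose coordinates $(z;u;v)\in{\bf C}\times{\bf C}^2\times{\bf C}^2$ on this hyperplane with $P_1=\{v=0\}$ and $P_2=\{u=0\}$. These meet at $a=(1;0;0)$. The equation of $Y$ restricts to
$$zB_0(u,v)+B_1(u,v)+B_2(u,v),$$
where the $B_i$ have bidegrees $(1,1)$, $(2,1)$ and $(1,2)$. Suppose that the $B_i$ have a common zero $(u,v)$ in ${\bf P}^1\times{\bf P}^1$. Then the plane through $a$, $(0;u;0)$ and $(0;0;v)$ lies in $Y$ and meets $P_1$ in a line, contrary to Lemma 4.1. So it suffices to find a common zero.

(i) Case $a\in P_3$. Here $P_3=\{v=Mu\}$ with $M$ invertible. Thus $B_0(u,Mu)=0$ and $B_1(u,Mu)=-B_2(u,Mu)$. A root of this binary cubic gives a common zero.

(ii) Case $a\notin P_3$. After changing $z$, we have $P_3=\{z=0,\ l(u)=m(v)\}$ for nonzero linear forms $l$ and $m$. Substituting the points $(0;m(v)u;l(u)v)$ of $P_3$ gives $mB_1+lB_2=0$. So $B_1=lB'$ and $B_2=-mB'$, with $B'$ of bidegree $(1,1)$. The forms $B_0$ and $B'$ have a common zero. ∎

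The planes meet transversally in $Y$. No three of them share a point, since they would then lie in a tangent hyperplane. Let $X(Y)$ be obtained from $\hat Y$ by blowing up the successive strict transforms of $P_1,\dots,P_{10}$. Each center is a plane blown up at distinct points. Thus $X(Y)$ is a smooth blowup of ${\bf P}^4$ along a $K3$ surface and ten rational surfaces.

Locally, the ideal of the union of two transverse planes is the product of their ideals. So $X(Y)$ is the blowup of $\hat Y$ along the ideal of $\bigcup P_i$, and it does not depend on the ordering. A basis of its Picard group is given by the hyperplane class $H$ of ${\bf P}^5$, the divisors $E_1,\dots,E_{10}$ over the planes, and the divisor $Q$ over $o$.

The *transcendental lattice* is the orthogonal complement of the Hodge classes in the middle cohomology. Rational centers contribute only Hodge classes. So by the blowup formula, the transcendental lattice of $X(Y)$ is that of $\Sigma$, up to sign and Tate twist.

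**Proposition 4.3.** *For each configuration $(Y,P_i)$ there are a configuration $(Y',P_i')$ and an isomorphism $X(Y)\cong X(Y')$ under which*
$$H'=2H-E_1-E_2-E_3,\qquad E_i'=H-E_j-E_k\quad(\{i,j,k\}=\{1,2,3\}),$$
*while $E_i'=E_i$ for $i\ge4$, and $Q'=Q$.*

*Proof.* (i) *The Cremona map.* By Lemma 4.2, there are coordinates $z=(x_1,x_2,x_3;y_1,y_2,y_3)$ with $P_i=\{x_i=y_j=y_k=0\}$ for $\{i,j,k\}=\{1,2,3\}$. Set
$$\sigma(z)=(x_1y_1,\,x_2y_2,\,x_3y_3;\ y_2y_3,\,y_3y_1,\,y_1y_2),$$
so that $\sigma(\sigma(z))=y_1y_2y_3\,z$. The ideal of $P_1\cup P_2\cup P_3$ is generated by the components of $\sigma$ and by $x_1x_2x_3$.

The plane $\{y=0\}$ meets $P_1$ in a line, so it does not lie in $Y$. Hence $x_1x_2x_3$ occurs in the equation $F$ of $Y$. For some bilinear form $\beta$ we may therefore write $F$, and define $F'$, by
$$F=x_1x_2x_3+\beta(\sigma(z),z),\qquad F'=x_1x_2x_3+\beta(z,\sigma(z)).$$
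Then $F\circ\sigma=y_1y_2y_3F'$ and $F'\circ\sigma=y_1y_2y_3F$. No $y_i$ divides $F'$. Thus $Y'=\{F'=0\}$ is an irreducible cubic, and $\sigma$ maps $Y$ birationally onto it.

The cubic $Y'$ contains the same three coordinate planes, which we call $P'_1,P'_2,P'_3$. On each of the two cubics, the components of $\sigma$ generate the ideal of the union of the three planes. So the graph $\Gamma$ of $\sigma|_Y$ is the blowup of this union in $Y$, and also in $Y'$.

(ii) *$Y'$ is smooth along these planes.* Suppose that $z=(\xi_1,\xi_2,0;0,0,\tau)\in P'_3$ is a singular point. Set
$$e=(0,0,1;0,0,0),\qquad v_1=(\xi_1,0,0;0,\tau,0),\qquad v_2=(0,\xi_2,0;\tau,0,0).$$
The derivatives of $F'$ at $z$ with respect to $x_3$, $y_1$ and $y_2$ are
$$\xi_1\xi_2+\tau\beta(z,e),\qquad\beta(z,v_1),\qquad\beta(z,v_2),\tag{4.3}$$
and they all vanish.

Suppose that $\tau\ne0$. For $w=re+sv_1+tv_2$ we have $\sigma(w)=st\tau z$, so
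$$F(w)=st\,\big[r\big(\xi_1\xi_2+\tau\beta(z,e)\big)+s\tau\beta(z,v_1)+t\tau\beta(z,v_2)\big]=0.$$
Thus $Y$ contains a plane which meets $P_1$ in the line $s=0$, contrary to Lemma 4.1.

Suppose that $\tau=0$. Then $\xi_1\xi_2=0$, and by symmetry $z=(1,0,0;0,0,0)=v_1$. Now (4.3) gives $\beta(z,z)=0$. But $dF=\beta(z,z)\,dy_1$ at this point, and $Y$ is smooth there. This is again a contradiction.

The graph $\Gamma$ has exactly one singular point, an ordinary node. It follows that the same is true of $Y'$, and that this node is not on $P'_1\cup P'_2\cup P'_3$.

(iii) *The exceptional divisors.* Let $\epsilon_i$ be the section defining $E_i$ on $\Gamma$, $i\le3$. The map $\Gamma\to Y'$ is given by $\sigma/(\epsilon_1\epsilon_2\epsilon_3)$, which proves the formula for $H'$. Write $y_3=\epsilon_1\epsilon_2\,s_3$. The ideal of $P'_3$ pulls back to
$$(x_3y_3,\,y_2y_3,\,y_3y_1)/(\epsilon_1\epsilon_2\epsilon_3)=s_3\cdot(x_3,y_2,y_1)/\epsilon_3=(s_3).$$
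So $E'_3=\{s_3=0\}$ has class $H-E_1-E_2$. The same argument applies to $E'_1$ and $E'_2$.

(iv) *The other planes.* Let $j\ge4$. On $P_j$, the map $\sigma$ is given by conics whose base scheme consists of three reduced points. So the points are not collinear, and the conics form the full net. Thus the strict transform $\tilde P_j\subset\Gamma$ maps birationally onto a plane $P'_j\subset Y'$, and the three lines joining the points are contracted. The plane $P'_j$ misses the node.

By Lemma 4.2, $y_3$ does not vanish identically on $P_j$. So $\tilde P_j\cap E'_3$ is one of the contracted lines, and $P'_j\cap P'_3$ is a single point. The same holds for $P'_1$ and $P'_2$.

For distinct $j,k\ge4$, the surfaces $\tilde P_j$ and $\tilde P_k$ meet in one point. The map $\Gamma\to Y'$ is an isomorphism away from $P'_1\cup P'_2\cup P'_3$, and $P'_j$ meets this set in finitely many points. So $P'_j\cap P'_k$ is finite and nonempty, and it is therefore a single point.

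(v) *The lattice.* The manifold $X(Y)$ is obtained from $\Gamma$ by blowing up the node and the surfaces $\tilde P_j$. So it is also obtained from $\hat Y'$ by blowing up the successive strict transforms of $P'_1,\dots,P'_{10}$. Hence $\Sigma$ and $\Sigma'$ have isomorphic transcendental lattices. Since $H^2$ of a $K3$ surface is unimodular, ${\rm Pic}(\Sigma')$ has the same rank and discriminant as $L$.

By (iv) we have $P'_i\cdot P'_j=1$, so $C'_i\cdot C'_j=0$ by (4.1). The other relations in (4.2) hold for any conics. Thus $h',C'_1,\dots,C'_{10}$ span a copy of $L$ in ${\rm Pic}(\Sigma')$. Comparing discriminants, we see that it is the whole lattice. So $(Y',P'_i)$ is a configuration. ∎

## §5. Primitive automorphisms.

Fix a configuration, and set $X=X(Y)$. Let $\Lambda\subset{\rm Pic}(X)$ be spanned by $H,E_1,\dots,E_{10}$. We give it the form $\langle\cdot,\cdot\rangle$ of signature $(1,10)$ for which this basis is orthogonal, $\langle H,H\rangle=1$ and $\langle E_i,E_i\rangle=-1$. By Appendix B,
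$$D^4=3\langle D,D\rangle^2\qquad\text{for }D\in\Lambda\otimes{\bf R}.\tag{5.1}$$

A *marking* is a map $\phi:{\bf Z}^{1,10}\to{\rm Pic}(X)$ which sends the standard basis to the classes $H',E'_1,\dots,E'_{10}$ given by some configuration $(Y',P'_i)$ and some isomorphism $X\cong X(Y')$ with $Q'=Q$. Let $\phi_0$ be the marking given by $Y$ itself.

The group $W_{10}$ is generated by the permutations of the last ten basis vectors and by the reflection which appears in Proposition 4.3. Hence $\phi_0\circ w$ is a marking for every $w\in W_{10}$.

**Proposition 5.1.** *Let $G$ be the set of $w\in W_{10}$ for which there is $f\in{\rm Aut}(X)$ with $f^*Q=Q$ and $f^*\circ\phi_0=\phi_0\circ w$. Then $G$ is a subgroup of finite index.*

*Proof.* It suffices to show that the automorphisms fixing $Q$ have finitely many orbits on the set of markings. Let $T$ be the transcendental lattice of $\Sigma$, with its Hodge structure. A marking gives a $K3$ surface $\Sigma'$, an identification of ${\rm Pic}(\Sigma')$ with $L$, and a Hodge isometry of its transcendental lattice with $T$. Thus $H^2(\Sigma',{\bf Z})$ is identified with one of the finitely many lattices between $L\oplus T$ and its dual.

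Suppose that two markings give the same lattice. Then there is a Hodge isometry $H^2(\Sigma')\cong H^2(\Sigma'')$ which matches the ample classes $h',h''$ and the conics $C'_i,C''_i$. By the Torelli theorem (see [Hu]), it is induced by an isomorphism of surfaces. This isomorphism extends to a linear map of ${\bf P}^4$, which matches the planes of the conics. It therefore lifts to an isomorphism $X(Y')\cong X(Y'')$ which matches the two bases of the Picard groups. So the two markings lie in the same orbit. ∎

*Proof of Theorem 3.* Let $w\in G$ have spectral radius $\lambda>1$, and let $f$ induce it. Since $w$ is an isometry of a form of signature $(1,10)$, the map $f^*$ is diagonalizable on $N^1(X)$. Its eigenvalues $\lambda^{\pm1}$ are simple, and the others have modulus 1. So $\delta_1(f)=\delta_3(f)=\lambda$.

The eigenvectors $\theta^\pm=\lim_{j\to\infty}\lambda^{-j}(f^{\pm j})^*H$ are nef and isotropic, and $\langle\theta^+,\theta^-\rangle>0$. By (5.1),
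$$(\theta^+)^2\cdot(\theta^-)^2>0,\tag{5.2}$$
and $\theta=\theta^++\theta^-$ is nef and big. In particular $(\theta^+)^2\ne0$, so $\delta_2(f)\ge\lambda^2$. Concavity gives equality.

The iterates of $f$ are maps of the same kind, so it remains to show that $f$ is primitive. If it is not, Lemma 1.3 gives an equivariant morphism $\pi:\tilde X\to B$ with $0<\dim B<4$. The space $N^1(\tilde X)$ is the direct sum of $N^1(X)$ and the span of the exceptional divisors, which are permuted. So our description of the eigenvalues holds on $N^1(\tilde X)$ as well.

The subspace $\pi^*N^1(B)$ is rational and invariant, so $f^*$ has determinant $\pm1$ on it. Thus it contains both of the classes $\theta^\pm$, or neither. It cannot contain both, by (5.2) and because $\dim B<4$.

So if $\eta$ is the pullback of an ample class from $B$, the classes $f^{j*}\eta$, $j\in{\bf Z}$, are bounded. For $a+b=3$ we have
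$$\eta\cdot(\theta^+)^a(\theta^-)^b=\lambda^{j(a-b)}\,f^{j*}\eta\cdot(\theta^+)^a(\theta^-)^b.$$
Since $a\ne b$, this number is zero, and hence $\eta\cdot\theta^3=0$. But $\theta$ is nef and big, and $\eta$ is nef and nonzero, so $\eta\cdot\theta^3>0$. This contradiction completes the proof. ∎

## §6. Parity of the dimension.

Let $f$ be as in Theorem 4. By Lemma 1.2, we may pass to an iterate and to an earlier stage of (0.1). So we assume that the last blowup has a center of codimension 2, and that the divisors $E_j=f^j(E)$ are distinct. We set $\ell_j=f^j_*\ell$, so that $K_X\cdot\ell_j=-1$. We fix an integral ample class $A$, and we define
$$\Delta=\sum_{|j|\le m}E_j,\qquad\gamma=\sum_{|j|\le m}\ell_j.$$

**Lemma 6.1.** *For large $m$, the divisor $\Delta$ is big.*

*Proof.* By (1.2), ${\cal K}(E)\ne{\bf C}$. Since $f$ is primitive, this field has transcendence degree $n$. ∎

**Lemma 6.2.** *For large $m$, the class $\gamma$ is positive on every nonzero nef class.*

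*Proof.* Choose $m$ so that the $\ell_j$ with $|j|\le m$ span the same space as all the $\ell_j$. Then the cone ${\cal F}$ of nef classes which vanish on $\gamma$ is $f$-invariant. Suppose that ${\cal F}\ne0$, and let $\theta$ lie in its relative interior. If a curve has $\theta\cdot C=0$, then all of ${\cal F}$ vanishes on $C$. So $\theta\cdot f^j(C)=0$ for all $j$.

We claim that no pseudo-effective class is negative on all of $\ell_0,\dots,\ell_\rho$. Otherwise, after a perturbation, there would be an effective ${\bf Q}$-divisor with this property. Add a suitable multiple of a relation (1.2) among $E_0,\dots,E_\rho$. This gives an equivalent effective divisor which omits one of these $E_j$. Since the lines $\ell_j$ cover $E_j$, that divisor is nonnegative on $\ell_j$. This proves the claim.

Choose $\epsilon>0$ with $\epsilon A\cdot\ell_j<1$ for $0\le j\le\rho$, and set $M_t=\epsilon A+t\theta$. By the claim, $K_X+M_t$ is not pseudo-effective for any $t>0$. By [BDPP], it is negative on a covering family of curves $C_t$. The Miyaoka–Mori theorem [Ko, II.5.8] then gives a rational curve $C$ through a general point with
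$$M_t\cdot C\le2n\,\frac{M_t\cdot C_t}{-K_X\cdot C_t}<2n.$$
Thus $A\cdot C<2n/\epsilon$ and $\theta\cdot C<2n/t$. Only finitely many curve classes satisfy the first inequality. So for large $t$ we obtain a covering family ${\cal C}$ of rational curves with $\theta\cdot C=0$.

Let $\pi_r:X\dashrightarrow B_r$ be the quotient which identifies points joined by chains of curves from the closures of the families $f^j({\cal C})$, $|j|\le r$ (see [Ko, IV.4]). Its general fibers are irreducible. The dimensions $\dim B_r<n$ are nonincreasing, so $\pi_r=\pi_{r+1}$ for large $r$. Since $f$ maps fibers of $\pi_r$ into fibers of $\pi_{r+1}$, this fibration is invariant. By primitivity, $B_r$ is a point.

By [Ko, IV.3.13.3], the curve classes of $X$ are then spanned by the components of the members of these families. The nef class $\theta$ vanishes on all of them, so $\theta=0$. This is a contradiction. ∎

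We set $A_j=f^j_*A$ and $u(j)=A_j\cdot A^{n-1}$. We write $\lesssim$ and $\approx$ for inequalities and equalities up to positive constants which do not depend on $j$, or on the nef class $D$. By Lemma 6.2,
$$\gamma\cdot D\approx A^{n-1}\cdot D\qquad\text{for nef }D.\tag{6.1}$$
With $R_j=R\circ f^{j*}$, the identity (1.1) becomes
$$E_j\cdot D^{n-1}=(\ell_j\cdot D)\,R_j(D).\tag{6.2}$$

**Lemma 6.3.** *We have $u(j)\approx u(-j)$, and there are only finitely many distinct polynomials $R_j$.*

*Proof.* A large multiple of $A$ exceeds each of $A_{\pm1}$ by an ample class, so $\ell_j\cdot A\approx\ell_{j+1}\cdot A$. Hence
$$\ell_j\cdot A\approx f^j_*\gamma\cdot A=\gamma\cdot A_{-j}\approx u(-j).$$
We also have $E_j\cdot A^{n-1}\lesssim u(j)$. By (6.2), $R_j(A)$ is a positive integer, and
$$1\le R_j(A)\lesssim u(j)/u(-j)\qquad\text{for all }j\in{\bf Z}.$$
Using this for both $j$ and $-j$, we find that $u(j)\approx u(-j)$, and that $R_j(A)$ takes only finitely many values. This holds for every integral ample class $A$. A polynomial of degree $n-2$ is determined by its values at a suitable finite set of such classes, so the second statement follows. ∎

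*Proof of Theorem 4.* By Lemma 6.3, $\delta:=\delta_1(f)=\delta_{n-1}(f)$. After passing to an iterate, we may also assume that $R_j=R$ for all $j$. The iterate is primitive, so Lemmas 6.1 and 6.2 apply to it.

Since $\Delta$ is big, each of $\Delta$ and $A$ is bounded by a multiple of the other, up to a pseudo-effective class. Thus (6.1) and (6.2) give, for nef $D$,
$$A_j\cdot D^{n-1}\approx f^j_*\Delta\cdot D^{n-1}=R(D)\,(\gamma\cdot f^{j*}D)\approx R(D)\,(A^{n-1}\cdot f^{j*}D).$$
Take $D=A_j+A_{-j}$ with $j>0$. Comparing this estimate for the indices $j$ and $0$, we obtain
$$\frac{D^n}{A\cdot D^{n-1}}\ \ge\ \frac{A_j\cdot D^{n-1}}{A\cdot D^{n-1}}\ \approx\ \frac{u(0)+u(-2j)}{u(j)+u(-j)}\ =\ \delta^{\,j+o(j)}.$$
By the Khovanskii–Teissier inequality, the left side is at most $(D^n/A^n)^{1/n}$. So $D^n\ge\delta^{\,nj+o(j)}$. On the other hand,
$$D^n=(A+A_{2j})^n=\big(\max_p\delta_p\big)^{2j+o(j)}.$$
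Hence $\max_p\delta_p\ge\delta^{n/2}$.

Concavity gives $\delta_p\le\delta^{\min(p,n-p)}$. Since $\delta>1$, it follows that $n$ is even and $\delta_{n/2}=\delta^{n/2}$. Concavity now forces equality for every $p$. ∎

## §A. Appendix: The sextic $K3$ surface.

The lattice $L$ has the orthogonal basis $\eta=h+\sum C_i,\ C_1,\dots,C_{10}$, with $\eta^2=26$. So it is even, of signature $(1,10)$. For $x=a\eta+\sum b_iC_i$ we have
$$x^2=2\Big(13a^2-\sum b_i^2\Big),\qquad h\cdot x=2\Big(13a+\sum b_i\Big).$$
It follows that
$$h\cdot x\ \text{is even},\qquad h\cdot x\equiv x^2\pmod 4.\tag{A.1}$$

*Lines and conics.* In a configuration, every curve on $\Sigma$ has even degree by (A.1). So there are no lines, and every conic is smooth. The class of a conic satisfies $\sum b_i=1-13a$ and $\sum b_i^2=13a^2+1$. The Cauchy–Schwarz inequality gives $(1-13a)^2\le10(13a^2+1)$, that is, $39a^2-26a-9\le0$. Thus $a=0$, and the conic is one of the $C_i$.

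*Existence.* An even lattice of signature $(1,10)$ embeds primitively in the $K3$ lattice [Ni, Theorem 1.12.4]. By the surjectivity of the period map (see [Hu]), there is a $K3$ surface $\Sigma$ with ${\rm Pic}(\Sigma)\cong L$. By (A.1), no class of square $-2$ is orthogonal to $h$. So after applying reflections and a sign, we may assume that $h$ is ample.

By (A.1) again, no isotropic class has degree 1, 2 or 3. The theorem of Saint-Donat [SD] then shows that $h$ embeds $\Sigma$ in ${\bf P}^4$ as the intersection of a quadric and a cubic. A singular quadric would contain a plane, and this plane would cut $\Sigma$ in a curve of odd degree 3. So the quadric is smooth. By Riemann–Roch, each class $C_i$ is effective. It has degree 2 and there are no lines, so it is a smooth conic. This gives a configuration.

## §B. Appendix: Intersection numbers.

*Proof of (4.1).* Let $H_0$ be the hyperplane class of ${\bf P}^4$, and let $S_C\subset\hat Y$ be the ruled surface over $C$. The plane $P$ is the strict transform of $\bar P$, which meets $\Sigma$ in the Cartier divisor $C$. The blowup formula [Fu, Theorem 6.7] gives $P=H_0^2-S_C$. Now use $H_0^4=1$, $H_0^2\cdot S_C=0$ and $S_C\cdot S_{C'}=-C\cdot C'$. ∎

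*Proof of (5.1).* The normal bundle of a plane in the smooth locus of a cubic fourfold has total Chern class $(1+t)^3/(1+3t)=1+3t^2$. Hence
$$H^4=3,\qquad H^3E_i=0,\qquad H^2E_i^2=-1,\qquad HE_i^3=0,\qquad E_i^4=3.$$
For $i\ne j$, the surface $E_i\cap E_j$ is ${\bf P}^1\times{\bf P}^1$. On it $H$ is trivial, while $E_i$ and $E_j$ restrict to ${\cal O}(-1,0)$ and ${\cal O}(0,-1)$. No three of the $E_i$ meet. So the only nonzero product involving two or more distinct $E_i$ is $E_i^2E_j^2=1$. For $D=dH-\sum m_iE_i$ we obtain
$$D^4=3d^4-6d^2\sum m_i^2+3\sum m_i^4+6\sum_{i<j}m_i^2m_j^2=3\Big(d^2-\sum m_i^2\Big)^2.\qquad∎$$
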